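\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\inj}{\mathrm{inj}}
\newcommand{\conj}{\mathrm{conj}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Hess}{\mathrm{Hess}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\qed}{\hspace*{\fill}q.e.d.\par\bigskip}
\begin{document}

\begin{center}
{\bf \large Ricci curvature, injectivity radius and sharp sphere theorems}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
By means of the transversal Jacobi equation and the strong maximum principle,
we show that a closed $n$-manifold with $\Ric\geq n-1$ and injectivity radius
at least $\sqrt{5/8}\,\pi$ is homeomorphic to a sphere. The constant does not
depend on $n$, and nothing is assumed about the sectional curvature. More
precisely, we find a threshold for the injectivity radius which forces
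$m$-connectedness, and prove that the only exceptions at the threshold are the
projective spaces. The resulting sphere theorem is optimal in dimensions $4$,
$8$ and $16$.
\end{abstract}

\vspace{1cm}
\noindent {\bf \S 1. Introduction}
\medskip

All manifolds below are complete and connected, of dimension $n\geq 2$. When
$\Ric\geq n-1$, the injectivity radius, the radius and the diameter satisfy
$\inj\leq\mathrm{rad}\leq\mathrm{diam}\leq\pi$, and by Cheng \cite{Ch} only the
unit sphere has diameter $\pi$. One would like to know how far such an invariant
can move from its extremal value before the topology of the sphere is lost. For
sectional curvature there are two sharp answers, the pinching theorem of Berger
and Klingenberg \cite{Be}, \cite{Kl} and the diameter theorem of Grove and
Shiohama \cite{GS}. In both, projective spaces sit exactly at the threshold.

For Ricci curvature, Shen and Zhu \cite{SZ} proved a diameter sphere theorem in
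dimension three. The examples of Anderson \cite{An} and Otsu \cite{Ot} exclude
such a theorem in all higher dimensions. There one has the theorems of Perelman
\cite{Pe}, Colding \cite{Co}, Cheeger--Colding \cite{CC} and Aubry \cite{Au},
which assume that the volume, the radius or the $n$-th eigenvalue is almost
extremal. Bessa \cite{Bs} and Paeng--Yun \cite{PY} assume almost maximal diameter
together with a lower bound on the injectivity or conjugate radius. All these
results are perturbative, with a small constant that depends on $n$. For the
radius this dependence cannot be removed, since the Einstein metric on
$S^{n/2}\times S^{n/2}$ has radius $\pi\sqrt{(n-2)/(n-1)}$. For the volume the
best constant is unknown even in dimension four, see \cite{LMZ}.

We show that for the injectivity radius there is an explicit answer, and that
the projective spaces appear once more at the threshold. Put
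\[
\ell(n,m)=\frac{\pi}{2}\sqrt{\frac{n+3m-4}{n-1}},\qquad 1\leq m\leq n-1 .
\]
Projective spaces carry their symmetric metrics, scaled so that $\Ric=n-1$.
\bigskip

\noindent{\bf Theorem 1} {\em Let $1\leq m\leq n-1$, and let $M^n$ satisfy
\[ \Ric\geq n-1,\qquad \inj\geq \ell(n,m). \]
Then either $\pi_1(M)=\dots=\pi_m(M)=0$, or $m\in\{1,2,4,8\}$ and $M$ is
isometric to $\mathbb{RP}^n$, $\mathbb{CP}^{n/2}$, $\mathbb{HP}^{n/4}$ or
$\mathbb{OP}^2$, respectively.}
\bigskip

Each of these projective spaces has $\inj=\ell(n,m)$ and $\pi_m\neq0$. So, for
example, among all manifolds of even dimension $n\geq4$ with $\Ric\geq n-1$ and
$\pi_2\neq0$, complex projective space is the unique one of largest injectivity
radius. The choice $m=\lfloor n/2\rfloor$ gives the sphere theorem:
\bigskip

\noindent{\bf Theorem 2} {\em Let $M^n$ satisfy $\Ric\geq n-1$ and
\[
\inj\geq\pi\sqrt{\frac{5n-8}{8(n-1)}}\quad (n\mbox{ even}),\qquad
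\inj\geq\pi\sqrt{\frac{5n-11}{8(n-1)}}\quad (n\mbox{ odd}).
\]
Then $M$ is homeomorphic to $S^n$, or isometric to one of $\mathbb{RP}^2$,
$\mathbb{RP}^3$, $\mathbb{CP}^2$, $\mathbb{HP}^2$, $\mathbb{OP}^2$. In
particular, in every dimension, $\Ric\geq n-1$ and
$\inj\geq\sqrt{5/8}\,\pi\approx0.79\pi$ imply that $M$ is homeomorphic to $S^n$.}
\bigskip

The constant is thus optimal for $n=2,3,4,8,16$. We do not know its optimal
value in the other dimensions. For even $n$, the product of spheres above shows
that it is at least $\pi\sqrt{(n-2)/(2n-2)}$, which tends to $0.707\ldots\pi$. We
make no claim about the smooth structure of $M$.

For simply connected manifolds it is enough to bound the conjugate radius,
apart from one borderline case which we leave open:
\bigskip

\noindent{\bf Theorem 3} {\em Let $2\leq m\leq n-1$, and let $M^n$ be simply
connected with
\[ \Ric\geq n-1,\qquad \conj\geq\ell(n,m), \]
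the second inequality being strict if $m=2$. Then $\inj\geq\ell(n,m)$, so that
Theorem 1 applies. In particular, if $\Ric\geq n-1$ and
$\conj\geq\sqrt{5/8}\,\pi$, the universal cover is homeomorphic to $S^n$.}
\bigskip

There are two close precedents. Hartman \cite{Hr} and Z. Shen \cite{Sh} proved
sphere theorems from a lower Ricci bound and an {\em upper bound on the
sectional curvature}. Such a bound controls every eigenvalue of the Jacobi
operator pointwise, and constants like ours then come from counting eigenvalues.
Wilhelm \cite{Wh} and Gumaer--Wilhelm \cite{GW} obtained connectedness and sphere
theorems from a lower bound on an {\em intermediate} Ricci curvature, in the
latter case combined with a bound on the conjugate radius. Under our hypotheses
only the trace of the Jacobi operator is controlled, and single sectional
curvatures may be very large and of either sign. The new points are that the
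sharp constant survives in this generality, and that equality is rigid.
\bigskip

\noindent {\bf \S 2. The proof}
\medskip

The passage from the index of geodesics to topology is classical Morse theory
\cite{Mi}. To estimate the index we use Wilking's transversal Jacobi equation
\cite{Wi}, which was applied to lower bounds on intermediate Ricci curvature in
\cite{GW} and \cite{GuW}. We split the normal bundle of a geodesic in two. One
part is handled by Wilking's equation. The other is handled by sine test fields,
as in Green's use of the conjugate radius \cite{Gr}. The two estimates must carry
the same weight before they can be added to give the Ricci curvature, and
Lemma 1 arranges this. Rigidity follows the pattern of the maximum principle
proof of the splitting theorem \cite{EH}; the required ellipticity is Lemma 5.

Fix $2\leq m\leq n-1$ and put $\kappa=n+3m-4=(n-m)+4(m-1)$. After rescaling, we
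assume in Lemmas 3--5 that
\begin{equation}\label{hyp}
\Ric\geq\kappa,\qquad \conj\geq\pi/2 .
\end{equation}
Geodesics have unit speed. Vector fields along a geodesic $\sigma$ are normal to
it, and are viewed as $\mathbb R^{n-1}$-valued functions by parallel transport.
We write $R=R(\cdot,\sigma')\sigma'$ and
\[ I(X,Y)=\int\ip{X',Y'}-\ip{RX,Y}\,dt . \]
The second half of (\ref{hyp}) says that $I\geq0$ on fields supported in an
interval of length $\pi/2$.

Call $\sigma:[0,\pi]\to M$ {\em standard} if $R$ is constant along it, with
eigenvalue $4$ of multiplicity $m-1$ and eigenvalue $1$ of multiplicity $n-m$. A
standard geodesic has conjugate points at $t=\pi/2$ and $t=\pi$ only, and its
index is $m-1$.

For $0\leq a\leq\pi/2$, let $\varphi_a(t)=\sin2(t-a)$ on $[a,a+\pi/2]$, and
$\varphi_a=0$ elsewhere.
\bigskip

\noindent{\bf Lemma 1} {\em Let
$\mu=\frac14(\delta_0+\delta_{\pi/2})+\frac32\sin 2a\,da$, a positive measure on
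$[0,\pi/2]$. Then
\[ \sin^2t=\int\varphi_a(t)^2\,d\mu(a),\qquad 0\leq t\leq\pi . \]}

\underline{\em Proof} By symmetry we may take $t\leq\pi/2$. We have
\[ \int_0^x\sin^2(x-y)\sin y\,dy=\tfrac13(1-\cos x)^2, \]
since both sides solve $F''+F=\sin^2x$ with $F(0)=F'(0)=0$. Taking $x=2t$ gives
$\int_0^t\varphi_a(t)^2\sin2a\,da=\frac23\sin^4t$. Finally,
$\frac14\sin^22t+\sin^4t=\sin^2t$.
\qed

Let $\Lambda$ be the space of Jacobi fields along $\sigma$ that vanish at a
given time $t_*$. Away from $t_*$ and its conjugate times, $J'=SJ$ for all
$J\in\Lambda$ defines a symmetric operator $S$, and $S'+S^2+R=0$. For a subspace
$W\subset\Lambda$ put
\[
V(t)=\{J(t):J\in W\}+\{J'(t):J\in W,\ J(t)=0\},\qquad H(t)=V(t)^\perp .
\]
Superscripts $V$ and $H$ denote components, and $P_V$, $P_H$ are the orthogonal
projections. The next lemma is the traced form of Wilking's equation. We include
the short proof.
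\bigskip

\noindent{\bf Lemma 2} {\em $V$ is a smooth subbundle of rank $\dim W$. Define
$A:V\to H$ by $AX=(X')^H$ for sections $X$ of $V$. Let $T$ be an open interval
with $t_*\notin T$, and suppose that $W$ contains every field of $\Lambda$ with a
zero in $T$. Then $\hat S=P_HS|_H$ extends smoothly over $T$, and there
\begin{gather}
((J^H)')^H=\hat SJ^H\qquad\mbox{for all }J\in\Lambda,\label{frame}\\
(\tr\hat S)'+|\hat S|^2+\tr_HR+3|A|^2=0.\label{wil}
\end{gather}}

\underline{\em Proof} On $\Lambda$ we have $\ip{J_1',J_2}=\ip{J_1,J_2'}$. Hence,
at each time $t_1$, the normal space is the orthogonal sum of
$\{J(t_1):J\in\Lambda\}$ and $\{J'(t_1):J\in\Lambda,\ J(t_1)=0\}$. Take a basis
of the fields in $W$ that vanish at $t_1$, complete it to a basis of $W$, and
divide the vanishing fields by $t-t_1$. This gives a smooth frame of $V$ near
$t_1$.

Where $S$ is defined, $A=P_HS|_V$. Comparing the $H$-components of $J'=SJ$ gives
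(\ref{frame}). Also $P_H'=-(A+A^*)$ and $\tr(P_HS^2)=|\hat S|^2+|A|^2$, so
\[
(\tr P_HS)'=-2|A|^2-\tr(P_HS^2)-\tr_HR ,
\]
which is (\ref{wil}). For $t\in T$, the orthogonal decomposition above shows that
$J\mapsto J(t)^H$ is an isomorphism from $\Lambda/W$ onto $H(t)$. So
(\ref{frame}) extends $\hat S$ smoothly across the conjugate times in $T$, and
(\ref{wil}) holds there by continuity.
\qed

We apply this from both ends of a geodesic $\sigma:[0,\pi]\to M$. Suppose that
\begin{equation}\label{t0}
\begin{array}{c}
t_0\in(\pi/2,\pi)\mbox{ is not conjugate to }0,\\
\mbox{and }\sigma|_{[0,t_0]}\mbox{ has index at most }m-1 .
\end{array}
\end{equation}
Let $\Lambda_0,S_0$ and $\Lambda_\pi,S_\pi$ correspond to $t_*=0$ and $t_*=\pi$.
By the Morse index theorem there is a subspace $W_0\subset\Lambda_0$ of dimension
$m-1$ which contains all fields of $\Lambda_0$ with a zero in $(0,t_0)$. It
defines $V$ on $[0,t_0]$. Since $\pi-t_0<\pi/2$, no nonzero field of
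$\Lambda_\pi$ vanishes in $[t_0,\pi)$. We define $V$ on $[t_0,\pi]$ by means of
\[ W_\pi=\{J\in\Lambda_\pi:J(t_0)\in V(t_0)\}. \]
Then $V$ is a continuous, piecewise smooth bundle of rank $m-1$ over $[0,\pi]$,
and $H$ has rank $n-m$. Lemma 2 defines $A$ and $\hat S$ on each piece.

Let $E_1,\dots,E_{m-1}$ be a continuous orthonormal frame of $V$ with
$(E_i')^V=0$, and define
\[ D=4-P_VR|_V+A^*A\ :\ V\to V . \]
Since $E_i'=AE_i$, sections $X=\sum x_iE_i$ and $Y=\sum y_iE_i$ satisfy
\begin{equation}\label{red}
I(X,Y)=\int\sum_i(x_i'y_i'-4x_iy_i)+\ip{DX,Y}\,dt .
\end{equation}
Finally, put
\[ B=S_0(t_0)-S_\pi(t_0),\qquad \eta=-\tr_{H(t_0)}B . \]
If $J$ is continuous, vanishes at $0$ and $\pi$, and is a Jacobi field on each of
$[0,t_0]$ and $[t_0,\pi]$, then $I(J,J)=\ip{BJ(t_0),J(t_0)}$.
\bigskip

\noindent{\bf Lemma 3} {\em Under (\ref{hyp}) and (\ref{t0}),
\begin{align}
\eta\sin^2t_0={}&\int_0^\pi\sin^2t\,
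\Big(\Ric(\sigma',\sigma')-\kappa+2|A|^2+|\hat S-\cot t|^2\Big)dt\nonumber\\
&+\sum_i\int I(\varphi_aE_i,\varphi_aE_i)\,d\mu(a).\label{key}
\end{align}
Every term on the right is nonnegative. Thus $\eta\geq0$, and if $\eta=0$ then
$\sigma$ is standard.}
\bigskip

\underline{\em Proof} By (\ref{wil}), on each of the two pieces,
\[
\Big(\sin^2t\;\tr(\hat S-\cot t)\Big)'
=\sin^2t\,\Big(n-m-\tr_HR-3|A|^2-|\hat S-\cot t|^2\Big).
\]
The definition of $D$ gives
\[ \tr_HR=\Ric(\sigma',\sigma')-4(m-1)-|A|^2+\tr D . \]
Integrate over $(0,t_0)$ and $(t_0,\pi)$ and add. There is no boundary term at
$0$ or $\pi$, because $|\hat S|\sin t$ is bounded. The two terms at $t_0$ add up
to $-\eta\sin^2t_0$. This proves (\ref{key}) with $\int_0^\pi\sin^2t\,\tr D\,dt$
in place of the last sum. By (\ref{red}),
\[ I(\varphi_aE_i,\varphi_aE_i)=\int\varphi_a^2\ip{DE_i,E_i}\,dt , \]
so the two expressions agree by Lemma 1. All terms are nonnegative by
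(\ref{hyp}).

Suppose that $\eta=0$. Then $A=0$, so $V$, $H$ and the $E_i$ are parallel. Also
$I(\varphi_aE_i,\varphi_aE_i)=0$ for all $a$, by continuity in $a$. As $I$ is
nonnegative on fields supported in $[a,a+\pi/2]$, the field $\varphi_aE_i$ is a
Jacobi field on that interval. Hence $R=4$ on $V$, and $R$ preserves $H$. The
fields $J^H$ in (\ref{frame}) are therefore Jacobi fields. They span $H$, and
they satisfy $(J^H)'=\cot t\;J^H$ because $\hat S=\cot t$. Hence $R=1$ on $H$.
\qed

\noindent{\bf Lemma 4} {\em Under (\ref{hyp}), a geodesic of length $\pi$ either
has index at least $m$ or is standard. Every longer geodesic has index at least
$m$.}
\bigskip

\underline{\em Proof} Let $\sigma:[0,\pi]\to M$ have index at most $m-1$. Choose
$t_0\in(\pi/2,\pi)$ later than all conjugate times in $(0,\pi)$. Then (\ref{t0})
holds, and $\sigma$ has the same index as $\sigma|_{[0,t_0]}$. The broken Jacobi
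fields described before Lemma 3 are $I$-orthogonal to all fields vanishing at
$0$, $t_0$ and $\pi$. A negative direction of $B$ would therefore increase the
index, so $B\geq0$. Hence $\eta\leq0$, and $\sigma$ is standard by Lemma 3.

A standard geodesic has index $m-1$ and ends at a conjugate point. Any proper
extension of it thus has index at least $m$.
\qed

The inequality $\tr_HB\leq0$ involves only $n-m$ directions, which is too
degenerate for the strong maximum principle. The next lemma controls the
remaining directions. It is essential that the bound is linear in $\eta$.
\bigskip

\noindent{\bf Lemma 5} {\em Assume (\ref{hyp}), and let $\sigma_0$ be standard.
There is a constant $C_0\geq1$ with the following property. If $\sigma'(0)$ is
close to $\sigma_0'(0)$ and $t_0$ is close to $3\pi/4$, then (\ref{t0}) holds for
$\sigma$, and
\[ |\tr_{V(t_0)}B|\leq C_0\,\eta . \]}

\underline{\em Proof} Since $3\pi/4$ is not conjugate to $0$ along $\sigma_0$,
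the time $t_0$ is not conjugate to $0$ along $\sigma$, and $\sigma|_{[0,t_0]}$
has index $m-1$.

We first show that $\sup|D|\to0$ as $(\sigma,t_0)\to(\sigma_0,3\pi/4)$. Let
$t_1,\dots,t_{m-1}$ be the conjugate times in $(0,t_0)$, repeated according to
multiplicity. They tend to $\pi/2$. Choose $J_i\in\Lambda_0$ with $J_i(t_i)=0$
and $|J_i'(t_i)|=1$, with orthogonal derivatives at repeated times. If
$t_i\neq t_k$, then
\[ \ip{J_i'(t_i),J_k(t_i)}=\ip{J_i(t_i),J_k'(t_i)}=0 . \]
Dividing by $t_i-t_k$, we see that $\ip{J_i'(t_i),J_k'(t_k)}\to0$. So any
sequence has a subsequence along which $J_i\to\frac12\sin2t\;e_i$ smoothly, where
$e_1,\dots,e_{m-1}$ is an orthonormal basis of the $4$-eigenspace of $\sigma_0$.
In particular the $J_i$ form a basis of $W_0$.

The fields $J_i(t)/(t(t-t_i))$ span $V$ over $[0,t_0]$, and converge smoothly to
nowhere vanishing multiples of the $e_i$. Over $[t_0,\pi]$ the same is true of
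the fields $\tilde J_i(t)/(\pi-t)$, where $\tilde J_i\in W_\pi$ agrees with $J_i$
at $t_0$. Hence $A\to0$ and $P_VR|_V\to4$ uniformly, and so $D\to0$ uniformly.

From now on $C$ denotes constants independent of $\sigma$ and $t_0$. Let
$\mathcal H$ be the space of $H^1$ sections of $V$ that vanish at $0$, $t_0$ and
$\pi$, with $\|\cdot\|$ the $H^1$ norm of the coefficients in the frame $E_i$.
The numbers $t_0$ and $\pi-t_0$ stay away from the multiples of $\pi/2$, and $D$
is small. By (\ref{red}), the form $I$ is therefore uniformly nondegenerate on
$\mathcal H$:
\begin{equation}\label{nd}
\|Z\|\leq C\sup\{I(Z,Y):Y\in\mathcal H,\ \|Y\|\leq1\},\qquad Z\in\mathcal H .
\end{equation}

Let $E$ be one of the $E_i$, and put $s(a)=I(\varphi_aE,\varphi_aE)\geq0$. By
(\ref{key}), $\int s\,d\mu\leq\eta$. Consider the field $X=\sin2t\;E$. Since
$\mu$ has atoms of mass $\frac14$ at $0$ and $\pi/2$,
\begin{equation}\label{XX}
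0\leq I(X,X)=s(0)+s(\pi/2)\leq4\eta .
\end{equation}

Next let $Y\in\mathcal H$, and put $Y_a=2\varphi_a\cot t\;Y$. This field is
supported in $[a,a+\pi/2]$. We have $0\leq\varphi_a\leq\pi\sin t$ and
$|\varphi_a'|\leq2$, so Hardy's inequality gives $\|Y_a\|\leq C\|Y\|$. By
Lemma 1, $\sin2t=2\cot t\int\varphi_a^2\,d\mu$. Using (\ref{red}) twice, we get
\[
I(X,Y)=\int_0^\pi\sin2t\,\ip{DE,Y}\,dt=\int I(\varphi_aE,Y_a)\,d\mu(a).
\]
On fields supported in $[a,a+\pi/2]$ the form $I$ is nonnegative, so it satisfies
the Cauchy--Schwarz inequality there. Thus
\begin{equation}\label{XY}
|I(X,Y)|\leq C\|Y\|\int\sqrt s\,d\mu\leq C\sqrt\eta\,\|Y\| .
\end{equation}

Let $J$ be the broken Jacobi field with $J(0)=J(\pi)=0$ and $J(t_0)=X(t_0)$. Its
two pieces belong to $W_0$ and $W_\pi$, so $J$ is a section of $V$ and
$Z=X-J\in\mathcal H$. Since $J$ is $I$-orthogonal to $\mathcal H$, we have
$I(Z,Y)=I(X,Y)$ for all $Y\in\mathcal H$. Now (\ref{nd}) and (\ref{XY}) give
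$\|Z\|\leq C\sqrt\eta$, and then $|I(Z,Z)|=|I(X,Z)|\leq C\eta$. Together with
(\ref{XX}) this yields
\[
\sin^2(2t_0)\,|\ip{BE(t_0),E(t_0)}|=|I(J,J)|=|I(X,X)-I(Z,Z)|\leq C\eta .
\]
As $\sin^22t_0$ is close to $1$, the lemma follows by summing over $E=E_i$.
\qed

\underline{\em Proof of Theorem 1} Suppose first that $m=1$ and $\pi_1(M)\neq0$.
Distinct lifts of a point to the universal cover are at distance at least
$2\,\inj\geq\pi$. By Cheng's theorem the cover is the unit sphere, and the only
nontrivial deck transformation is the antipodal map. So $M=\mathbb{RP}^n$.

Now let $m\geq2$. Rescale so that $\Ric\geq\kappa$ and $\inj\geq\pi/2$. Then
(\ref{hyp}) holds, and every nonconstant geodesic loop has length at least $\pi$.
We use the following fact from Morse theory \cite[Theorem 22.1]{Mi}: if all
nonconstant geodesic loops at a point $p$ have index at least $k$, then
$\pi_j(\Omega_pM)=0$ for $j<k$, that is, $M$ is $k$-connected. By Lemma 4 this
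applies with $k=m-1$. In particular $M$ is simply connected.

Assume that $M$ is not $m$-connected, and fix any $p\in M$. Then some nonconstant
geodesic loop at $p$ has index less than $m$. By Lemma 4 it has length $\pi$ and
is standard. So the set
\[
\mathcal Z=\{v\in T_pM:\ |v|=1,\ \exp_p(\pi v)=p,\
\exp_p(tv)|_{[0,\pi]}\mbox{ is standard}\}
\]
is nonempty. It is clearly closed.
\medskip

\underline{\em Claim}: $\mathcal Z$ is open in the unit sphere of $T_pM$.
\medskip

Let $\sigma_0$ be the loop given by $v\in\mathcal Z$, and put
$q=\sigma_0(3\pi/4)$. The map $\exp_p$ is a diffeomorphism from a neighborhood of
$3\pi v/4$ onto a neighborhood $U$ of $q$. Each $x\in U$ is thus reached from $p$
by a geodesic $\sigma_x$ close to $\sigma_0$, at a time $L(x)$ which is smooth in
$x$. We extend $\sigma_x$ to $[0,\pi]$. The function $\rho=d(p,\cdot)$ is also
smooth near $q$, since $\rho(q)=\pi/4<\inj$. Define
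\[ f=L+\rho-\pi . \]
Then $f(q)=0$. Moreover $f\geq0$, because $\sigma_x$ minimizes up to time
$\pi/2$, and so
\[ \pi/2=d\big(p,\sigma_x(\pi/2)\big)\leq\rho(x)+L(x)-\pi/2 . \]

Shrink $U$ so that Lemma 5 applies to $\sigma_x$ with $t_0=L(x)$. Let
$y=\sigma_x(\pi)$. At $x$ we have
\[ \Hess\,L=S_0(t_0),\qquad \Hess\,d(y,\cdot)=-S_\pi(t_0), \]
where the operators are extended by zero in the direction of $\sigma_x'$. Also
\[ y=\exp_x\big((\rho-f)\nabla L\big),\qquad p=\exp_x(-\rho\nabla\rho). \]
These two tangent vectors differ by $\rho\nabla f-f\nabla L$. Hence
\begin{equation}\label{yp}
d(y,p)\leq C(|\nabla f|+f).
\end{equation}
The distance function of $M$ is smooth near $(p,q)$, so the Hessians of $\rho$
and $d(y,\cdot)$ at $x$ differ by at most $C\,d(y,p)$. Therefore
\begin{equation}\label{hess}
|\Hess\,f-B|\leq C(|\nabla f|+f).
\end{equation}

At $x$ put $P=P_H+C_0^{-1}P_V+\sigma_x'\otimes\sigma_x'$. The eigenvalues of $P$
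lie in $[C_0^{-1},1]$, and Lemma 5 gives
\[ \tr(PB)=-\eta+C_0^{-1}\tr_VB\leq0 . \]
By (\ref{hess}),
\[ \tr(P\,\Hess\,f)\leq C(|\nabla f|+f)\qquad\mbox{on }U. \]
Write $|\nabla f|=\ip{b,\nabla f}$ with $|b|\leq1$. Then $f$ is a nonnegative
supersolution of a uniformly elliptic operator with bounded coefficients and
nonpositive zeroth order term. Hopf's strong maximum principle
\cite[Theorem 3.5]{GT}, which needs no continuity of the coefficients, shows that
$f\equiv0$ near $q$.

For $x$ near $q$ we now get $\sigma_x(\pi)=p$ from (\ref{yp}), and $B=0$ from
(\ref{hess}). So $\sigma_x$ is standard by Lemma 3. The vectors $\sigma_x'(0)$
fill a neighborhood of $v$, and the claim is proved.
\medskip

It follows that $\mathcal Z$ is the whole unit sphere. Since $p$ was arbitrary,
every geodesic of length $\pi$ in $M$ is standard. Thus $(\nabla_vR)(w,v)v=0$ for
all tangent vectors $v,w$, which implies that $M$ is locally symmetric
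\cite[Chapter 2]{Bes}. Being simply connected, $M$ is a symmetric space. Its
sectional curvatures lie in $[1,4]$ and are not constant, so it is a complex,
quaternionic or octonionic projective space. In these spaces the eigenvalue $4$
has multiplicity $1$, $3$ or $7$, respectively. Hence $m=2$, $4$ or $8$, and $M$
is the corresponding space.
\qed

\underline{\em Proof of Theorem 2} The two constants are the values of
$\ell(n,\lfloor n/2\rfloor)$, and both are less than $\sqrt{5/8}\,\pi$. The
projective spaces of Theorem 1 with $m=\lfloor n/2\rfloor$ are the five listed,
and their injectivity radius equals $\ell(n,m)$. Otherwise $M$ is
$\lfloor n/2\rfloor$-connected, and hence a homotopy sphere by Poincar\'e
duality. For $n\geq3$ it is homeomorphic to $S^n$ by the theorems of Hamilton
\cite{Ha}, Freedman \cite{Fr} and Smale \cite{Sm}. The case $n=2$ is classical.
\qed

\underline{\em Proof of Theorem 3} We follow Klingenberg's lifting argument
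\cite{Kl}. Rescale so that (\ref{hyp}) holds. By Lemma 4, every geodesic of
length $\pi$ has index at least $2$. This is clear if $m\geq3$. If $m=2$, then
$\conj>\pi/2$ and there are no standard geodesics. Since the index is lower
semicontinuous and the unit tangent bundle is compact, there is $\delta>0$ such
that all geodesics of length at least $\pi-\delta$ have index at least $2$.

Fix $p$, and let $\Omega'$ be the space of loops $c:[0,1]\to M$ at $p$ with
$\int|c'|^2<\pi^2$. By Morse theory \cite[\S22]{Mi}, any path in $\Omega_pM$ with
endpoints in $\Omega'$ can be deformed into $\Omega'$, keeping its endpoints
fixed. As $M$ is simply connected, $\Omega'$ is connected.

Cut $c\in\Omega'$ into two arcs, each shorter than $\pi/2$ and each oriented to
start at $p$. The map $\exp_p$ is nonsingular on the open ball of radius $\pi/2$.
By the Gauss lemma both arcs lift to this ball, starting from the origin. Whether
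the two lifts end at the same point is independent of the cut and locally
constant in $c$. They do so for the constant loop, and hence for all
$c\in\Omega'$. For a nonconstant geodesic loop $c$, cut at its midpoint, this
would mean $c'(1)=-c'(0)$. Then $c(1-t)=c(t)$ and $c'(1/2)=0$, which is absurd.
So no nonconstant geodesic loop is shorter than $\pi$. Together with
$\conj\geq\pi/2$, this gives $\inj\geq\pi/2$.

For the last statement, pass to the universal cover. If $n\geq4$, apply what we
have proved with $m=\lfloor n/2\rfloor$ and use Theorem 2; the exceptional spaces
have $\conj=\ell(n,m)<\sqrt{5/8}\,\pi$. For $n=3$ the statement follows from
Hamilton's theorem, and for $n=2$ it is classical.
\qed

\end{document}
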